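\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Triply-graded link homology and link cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\head}[1]{\vspace{0.2in}{\bf #1}\par\nopagebreak\noindent}

\begin{document}
\maketitle
\baselineskip 14pt

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\kk{\Bbbk}
\def\cH{\mathcal H}
\def\HH{\mathrm{HH}}
\def\Hom{\mathrm{Hom}}
\def\gl{\mathfrak{gl}}
\def\lra{\longrightarrow}
\def\hot{\mathrm{h.o.t.}}

\begin{abstract}
We prove that triply-graded link homology, with any coefficients, is
functorial for cobordisms in $S^3\times[0,1]$ all of whose components
reach the outgoing link. In particular, it is defined up to canonical
isomorphism. The restriction on cobordisms cannot be dropped.
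\end{abstract}

\head{Soergel bimodules and Hochschild homology.}
Let $R=\Z[x_1,\dots,x_m]$, with $\deg x_i=2$. Let $R_i$ be the subring
fixed by the transposition of $x_i$ and $x_{i+1}$, and put
$B_i=R\otimes_{R_i}R$. In this paper a \emph{Soergel bimodule} is a finite
direct sum of tensor products of the $B_i$, with grading shifts. On a
bimodule, $x_i$ denotes the left action and $x_i'$ the right action.
Rouquier's complexes [R] are
$$F(\sigma_i)=\big(R\{2\}\xrightarrow{\mathrm{rb}}B_i\big),\qquad
F(\sigma_i^{-1})=\big(B_i\{-2\}\xrightarrow{\mathrm{br}}R\{-2\}\big),$$
with $B_i$ in cohomological degree $0$,
$\mathrm{br}(1\otimes1)=1$ and
$\mathrm{rb}(1)=x_i\otimes1-1\otimes x_{i+1}$. A braid word $\sigma$
gives the tensor product $F(\sigma)$ of these complexes.

Each edge $p$ of the braid diagram carries a variable $x_p$, which acts
on $F(\sigma)$. Both composites of $\mathrm{rb}$ and $\mathrm{br}$ are
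multiplication by $x_i-x_{i+1}'=x_i'-x_{i+1}$. So the variables of
consecutive edges of a strand are homotopic, by a homotopy that commutes
with all edge variables.

The Hochschild homology $\HH(M)=\bigoplus_j\HH_j(M)$ is computed by the
Koszul complex $M\otimes\Lambda[dx_1,\dots,dx_m]$ with differential
$\sum_i(x_i-x_i')\iota_i$. Here $\deg dx_i=2$, and $\iota_i$ is the
contraction that removes $dx_i$.

We need an integral form of Rasmussen's differentials [Ra]. For the
elementary symmetric polynomials $e_l$, choose homogeneous $e_{li}$ with
$e_l(x)-e_l(x')=\sum_i(x_i-x_i')e_{li}(x,x')$. Since $e_l(x)=e_l(x')$ on a
Soergel bimodule, multiplication by $\omega_l=\sum_ie_{li}\,dx_i$
anticommutes with the Koszul differential. Expanding
$d\log\prod_i(1-x_iT)$ in $T$ gives symmetric integer polynomials
$g_{nl}$ with $\sum_ix_i^ndx_i=\sum_lg_{nl}\,de_l$. Put
$$d_n=\sum_lg_{nl}\,\omega_l:\ \HH_j(M)\lra\HH_{j+1}(M),\qquad n\ge0.$$
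These operators are natural in $M$, anticommute and have square zero. For
$M=R$ they multiply a differential form by $\sum x_i^ndx_i$. On $\HH(M)$
we have $x_i=x_i'$ and $e_{li}=\partial e_l/\partial x_i$, hence
\begin{equation}\label{contraction}
d_n\iota_i+\iota_id_n=x_i^n .
\end{equation}
For a polynomial $P=\sum p_nx^n$ we write $d_P=\sum p_nd_n$. The usual sign
rule is used in all total complexes.

\head{Link homology and cobordisms.}
Fix a commutative ring $\kk$. For a braid word $\sigma$ on $m$ strands with
exponent sum $w$, let $\cH(\sigma)$ be the cohomology of the complex
$\HH(F(\sigma))\otimes\kk$. An element of $\HH_j(F^i(\sigma))$ of internal
degree $\delta$ is given the tridegree
$$a=m-w-2j,\qquad q=\delta+a,\qquad t=i+w+j-m .$$
Each component $c$ of the closure $\widehat\sigma$ gives an operator $x_c$
on $\cH(\sigma)$, of tridegree $(0,2,0)$. The operator $d_n$ has tridegree
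$(-2,2n,1)$.

A \emph{cobordism} from $L_0$ to $L_1$ is a smooth compact oriented surface
$\Sigma\subset S^3\times[0,1]$ with incoming end $L_0$ and outgoing end
$L_1$. Borrowing a term from string topology [CG], we say that $\Sigma$ has
\emph{positive boundary} if each of its components meets $L_1$. Traces of
isotopies, concordances and connected cobordisms to a nonempty link all
have positive boundary. Local maxima are allowed.

\begin{theorem}\label{main}
Every cobordism $\Sigma$ with positive boundary from $\widehat\sigma$ to
$\widehat{\sigma'}$ induces a $\kk$-linear map
$\cH(\Sigma):\cH(\sigma)\to\cH(\sigma')$ of tridegree
$(-\chi(\Sigma),\chi(\Sigma),0)$, with the following properties.
\begin{itemize}
\item[(a)] The map depends only on the isotopy class of $\Sigma$ rel
boundary in $S^3\times[0,1]$. Product cobordisms induce identity maps, and
$\cH(\Sigma_2\circ\Sigma_1)=\cH(\Sigma_2)\cH(\Sigma_1)$.
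\item[(b)] If components $c\subset\widehat\sigma$ and
$c'\subset\widehat{\sigma'}$ lie on the same component of $\Sigma$, then
$\cH(\Sigma)x_c=x_{c'}\cH(\Sigma)$. Also $\cH(\Sigma)d_n=d_n\cH(\Sigma)$
for all $n\ge0$.
\item[(c)] A braid relation applied to $\sigma$ induces, up to sign, the
map given by Rouquier's homotopy equivalence.
\item[(d)] In each tridegree, $\cH(\Sigma)$ is computed up to sign by the
$\gl_N$ cobordism map for all large even $N$, through formulas
(\ref{psi}) and (\ref{definition}) below.
\end{itemize}
\end{theorem}

For a link $L$, consider all pairs consisting of a braid word $\sigma$ and
an isotopy from $\widehat\sigma$ to $L$. By (a), the groups $\cH(\sigma)$
form a transitive system over these pairs. They therefore define a group
$\cH(L)$, and $\cH$ is a functor on links in $S^3$ and cobordisms with
positive boundary.

Khovanov's theorem [Kh, Theorem 1], which rests on [KR], says that the
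\emph{isomorphism class} of the reduced rational homology is a link
invariant. Krasner [Kr] proved invariance over $\Z$. Elias and Krasner
[EKr] proved functoriality for braid cobordisms, which fix the number of
strands and exclude Markov moves. Recently Ballinger and Conners [BC]
extended the invariant to oriented tangles; they note that functoriality
for general link cobordisms is not known. Theorem~\ref{main}, together with
the next observation, answers this question.

\begin{prop}
If $\kk\ne0$, no functor on the category of all link cobordisms has the
values $\cH(\sigma)$ and satisfies the first identity in (b).
\end{prop}

\emph{Proof.} Let $\Sigma$ be the standard pair of pants from the unknot to
the two-component unlink. By (b), the image of its map is killed by
$x_1-x_2$. The homology of the unlink is
$\kk[x_1,x_2]\otimes\Lambda[dx_1,dx_2]$, so the map is zero. Capping off one
leg turns $\Sigma$ into a product cobordism. The identity map of the
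unknot homology would then be zero. $\square$

\vspace{0.1in}

The proof of Theorem~\ref{main} starts from the functoriality of $\gl_N$
homology [ETW], [MWW], and from Rasmussen's theorem [Ra] that for knots
the reduced $\gl_N$ groups stabilize to the reduced triply-graded ones.
Two things must be added. First, the unreduced $\gl_N$ groups do not see
all of $\cH$, so we use complexes of modules over the variables of marked
points. Second, the cobordism maps must be shown not to depend on $N$. For
this we deform $x^{N+2}$ to $x^N(x+1)^2$.

\head{Foams.}
Let $N\ge4$. Let $P$ be the generic monic polynomial of degree $N$, with
roots $X_1,\dots,X_N$ of degree $2$, and let $S$ be the polynomial ring
over $\Z$ on its coefficients. We use the same letter $P$ for
specializations, which are obtained by base change from $S$. We recall
three facts about $\gl_N$ foams.

\vspace{0.05in}
(F1) \emph{Evaluation} [RW], [ETW]. A coloring of a closed foam $G$ assigns
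sets of pigments from $\{1,\dots,N\}$ to its facets. Let $G_i$ be the
surface of facets that have pigment $i$, and $G_{ij}$ the surface of facets
that have exactly one of $i,j$. The value of $G$ is
\begin{equation}\label{evaluation}
\sum_{\rm colorings}\pm\,
\frac{\text{product of the decorations}}
{\prod_{i<j}(X_i-X_j)^{\chi(G_{ij})/2}} .
\end{equation}
The sign of a coloring is unchanged if unused pigments $N+1,N+2,\dots$ are
added. The state space of a closed web is spanned by the foams that it
bounds, modulo the kernel of the pairing with the mirror web. It is a free
graded $S$-module, and the pairing is perfect. Over $\Q(X_1,\dots,X_N)$ it
has a basis indexed by the colorings of the web, in which a dot acts by
the $X_i$ of its edge. Morphisms between webs with boundary form the state
space of the web obtained by gluing them. A circle has state space
$S[x]/(P)$. Closing one strand of a wide edge multiplies the graded rank
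by the quantum integer $[N-1]$.

\vspace{0.05in}
(F2) \emph{Bimodules} [MV], [QR], [KRW]. There is a monoidal functor from
Soergel bimodules to foams. It takes $B_i$ to a wide edge, variables to
dots, and $\mathrm{rb},\mathrm{br}$ to the zip and unzip, up to sign. Its
formulas do not involve $N$. They use only braid-like foams, for which
each $G_i$ is a union of vertical sheets. The functor is defined over $\Z$
because the generators of [EKh] generate the bimodule maps over $\Z$ [Ab]
and the spaces of foams have no torsion.

For a tensor product $M$ of $r$ bimodules $B_i$, let $\langle M\rangle$ be
the state space of the closure of its web, shifted by $\{r\}$. This is
also the space of foams from the identity web to the web of $M$.

\vspace{0.05in}
(F3) \emph{Tangles} [ETW]. Assign to a crossing the image of
$F(\sigma_i^{\pm1})$, shifted by $\{\mp(N+1)\}$, with the parallel
resolution in homological degree $0$. Gluing gives a complex $C_P(T)$ for
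each oriented tangle diagram $T$. Reidemeister moves induce homotopy
equivalences, and Morse moves induce the cup, cap and saddle foams, up to
sign. The composite along a movie depends, up to homotopy, only on the
isotopy class of the tangle cobordism. For links it has degree
$(1-N)\chi(\Sigma)$. As explained in [ETW], all this holds over $\Z$.

\vspace{0.05in}
Call a tangle \emph{layered} if it consists of unknotted arcs lying in
separate horizontal layers. If $T,T'$ are diagrams of a layered tangle with
$r$ arcs, then $\Hom(C_P(T),C_P(T'))$ is the complex of an unlink. Its
cohomology therefore lies in homological degree $0$, and is free of rank
one over $S[x_1,\dots,x_r]/(P(x_1),\dots,P(x_r))$. Following the method of
[BN], we use this often, under the name \emph{rigidity}.

\head{Hochschild homology resolves the state spaces.}
Since $\HH_m(M)=\Hom(R,M)\,dx_1\cdots dx_m$, the functor (F2) gives a
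natural map $\varepsilon:\HH_m(M)\otimes S\to\langle M\rangle$. In
characteristic zero the next statement is essentially contained in [Ra]
and [QRS]. We need it over $\Z$ and for this particular map.

\begin{prop}\label{resolution}
For every Soergel bimodule $M$ the sequence
$$0\to\HH_0(M)\otimes S\xrightarrow{d_P}\cdots\xrightarrow{d_P}
\HH_m(M)\otimes S\xrightarrow{\varepsilon}\langle M\rangle\to0$$
is an exact sequence of free $S$-modules. It is homogeneous if $\HH_j$ is
shifted by $\{(N+1)(m-2j)\}$.
\end{prop}

\emph{Proof.} We first prove three claims:
\begin{itemize}
\item[(i)] $\HH_j(M)$ is free over $\Z[e_1,\dots,e_m]$;
\item[(ii)] $\varepsilon$ is onto;
\item[(iii)] $\sum_j(-1)^{m-j}q^{(N+1)(m-2j)}\,\mathrm{rk}_q\HH_j(M)
=\mathrm{rk}_q\langle M\rangle$,
\end{itemize}
where graded ranks are taken over $\Z$ on the left and over $S$ on the
right. Claims (i) and (ii) pass to direct summands, and both sides of
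(iii) are additive. All three are invariant under cyclic permutation of
the factors of $M$. For (ii) this is because $B_i$ is its own left and
right adjoint, and a monoidal functor preserves adjunctions.

We use Wu's induction [W], on $m$ and then on the sum of the indices of the
factors. If $B_{m-1}$ occurs twice, then after commuting distant factors
the word contains $B_iB_i$ or $B_{i+1}B_iB_{i+1}$. The isomorphisms
$$B_iB_i\cong B_i\oplus B_i\{2\},\qquad
B_{i+1}B_iB_{i+1}\oplus B_i\{2\}\cong B_iB_{i+1}B_i\oplus B_{i+1}\{2\}$$
then lower the sum. We are left with $M=M'[x_m]$ and
$M=M'[x_m]\otimes_RB_{m-1}$, where $M'$ lives on $m-1$ strands.

The bimodule $B_{m-1}$ is cut out by the regular sequence consisting of
$x_i-x_i'$ for $i<m-1$, of $x_{m-1}+x_m-x_{m-1}'-x_m'$, and of
$(x_m-x_m')(x_m-x_{m-1}')$. Putting $x_m'=x_m$ in its Koszul resolution
leaves the Koszul resolution of the identity bimodule on $m-1$ strands and
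one zero entry of degree $4$. So in both cases
$$\HH(M)\cong\HH(M')\otimes\Z[x_m]\otimes\Lambda[\xi],$$
with $\xi$ of Hochschild degree one and of internal degree $2$,
respectively $4$. This gives (i). It multiplies the left side of (iii) by
$[N]$, respectively $q[N-1]$, in agreement with (F1). Claim (ii) is clear in
the first case. In the second, invariance under the first Reidemeister
move says that $\mathrm{rb}$ maps $\langle M'[x_m]\rangle$ onto
$\langle M\rangle$, and (ii) follows by naturality.

Next, $\varepsilon d_P=0$. This holds for $M=R$, where the sequence is the
Koszul resolution of $S[x_1,\dots,x_m]/(P(x_i))$. By naturality, an element
of the image of $\varepsilon d_P$ is killed by every bimodule map $M\to R$.
By (ii) and adjunction, these maps span all foams from the web of $M$ to
the identity web. The element thus pairs to zero with every foam, and is
zero.

Finally, specialize to $P=x^N$ and reduce modulo a prime $p$. By
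(\ref{contraction}), the homology of $(\HH(M)\otimes\mathbb F_p,d_N)$ is
killed by each $x_i^N$, so it is finite-dimensional. By (i), this is a
complex of length $m$ of free modules over a polynomial ring in $m$
variables. The acyclicity lemma [PS] says that such a complex with
finite-dimensional homology is exact except at its last term. By (ii) and
(iii), $\varepsilon$ maps the cokernel isomorphically onto the reduction of
$\langle M\rangle$. So the sequence is exact after each of these
reductions, and the graded Nakayama lemma shows that it is exact over $S$.
$\square$

\vspace{0.1in}
Being a bounded exact sequence of free modules, it stays exact under base
change.

\head{Marked cobordisms.}
A \emph{marked diagram} $D$ has a finite set $I$ of points on its edges. The
ring $S[z]=S[z_p:p\in I]$ acts on $C_P(D)$ by $z_p=x_p$. A \emph{marked
cobordism} carries disjoint arcs, indexed by $I$, that join the marks at
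its two ends and are \emph{monotone}: the time coordinate $\tau$ has no
critical point on them.

The slide maps below go back to [HN] and [BLS]. For Khovanov homology over
$\mathbb F_2$, a more general form of the next result is due to Nahm [N].

\begin{prop}\label{marked}
A marked cobordism in $\R^3\times[0,1]$ induces a morphism
$\Phi_P:C_P(D)\to C_P(D')$ in the derived category of $S[z]$-modules. It is
invariant under isotopy through marked cobordisms and respects
composition. Forgetting arcs corresponds to restricting scalars, and with
no arcs $\Phi_P$ is the map of (F3). For $P=x^N$ it is also invariant under
isotopy in $S^3\times[0,1]$.
\end{prop}

\emph{Proof.} For a marked tangle diagram put
$$\widetilde C(T)=C_P(T)[z]\otimes\Lambda[\eta_p:p\in I],
\quad\text{with differential}\quad
d+\sum_p(x_p-z_p)\,\partial/\partial\eta_p ,$$
where $\eta_p$ has homological degree $-1$. This construction commutes with
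gluing. For a link diagram, $z_p\mapsto x_p$, $\eta_p\mapsto0$ is an
$S[z]$-linear quasi-isomorphism $\widetilde C(D)\to C_P(D)$.

A generic movie consists of planar isotopies, Reidemeister and Morse moves
away from the marks, and slides of a mark through a crossing. For all but
the slides we use the maps of (F3). For a slide from $p$ to $p'$, write
$x_p-x_{p'}=dh+hd$, where $h$ is the reverse zip or unzip at the crossing,
and use the isomorphism $1+h\,\partial/\partial\eta_p$. All these maps
preserve the subcomplex in which a given set of the $z_p,\eta_p$ does not
occur. This subcomplex is the complex for the remaining marks, and its
inclusion is a quasi-isomorphism. This proves the assertion on forgetting
arcs.

Consider a generic isotopy $\Sigma_s$. As in the proof of the movie move
theorem [CS], the movie changes by more than a planar isotopy at only
finitely many $s$. Each change happens in a short time interval and inside
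disjoint small discs, centred at the points where the projection of the
marked link is not regular at the critical moment. In each disc the old
and new movies present isotopic tangle cobordisms. Moves in different
discs commute, so we may work in one disc. If it has no marks, (F3)
applies.

Otherwise its centre is the projection of a mark. In the four-dimensional
space of triples ($s$, $\tau$, point of the plane), the marks sweep out
surfaces and the critical points of $\tau$ sweep out curves. Generically
these are disjoint. So over the disc the link consists of short arcs at
distinct heights, and the first and last frames $T,T'$ are diagrams of a
layered tangle. Eliminating the $z_p$ and the $\eta_p$ of the target shows
that $\Hom_{S[z]}(\widetilde C(T),\widetilde C(T'))$ is quasi-isomorphic to
$$\Hom(C_P(T),C_P(T'))\otimes\Lambda[\eta_p^*]$$
with a twisted differential, where $\eta_p^*$ has degree $+1$. Forgetting
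the marks is the quotient by the terms that contain some $\eta_p^*$. By
rigidity, those terms have cohomology only in positive degrees. Forgetting
the marks is therefore injective on homotopy classes of maps. The two
unmarked maps agree by (F3), so the marked maps agree.

Passing to $S^3$ adds one relation, the sweep-around move [MWW]. In it an
unmarked arc travels over the rest of the diagram and returns under it,
and the rest may be taken to be a braid with all strands but one closed.
By [MWW], for $P=x^N$ the unmarked map is the identity on homology. As they
do, we call a crossing \emph{external} if it involves the moving arc, and
split the homological degree into internal and external parts.

Represent each third Reidemeister move in the usual way, as a map of
cones. It consists of equivalences that carry the arc past the two
resolutions of the internal crossing, the one for the parallel resolution
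being the identity, and of a homotopy that lowers the external degree. By
rigidity, this choice changes the total map at most by a sign
$\epsilon$. The first and second moves preserve the external degree, and a
slide is the identity plus a term that lowers it. The first and last
frames have no external crossings, so all the lowering terms drop out. The
marked map is thus $\epsilon\varphi\otimes1$, where $\varphi$ is an
endomorphism of $C_P(D)$ that does not depend on the marks and preserves
each vertex of the cube of resolutions. We show that $\varphi=1$ and
$\epsilon=1$, working over $S$.

Putting marks on all edges shows that $\varphi$ commutes with all dots, so
it is diagonal in the basis of colorings. Since it has degree zero, its
eigenvalues are constants. Hence $C_P(D)\otimes\C$ splits into
eigencomplexes. By [MWW] and Nakayama's lemma, those with eigenvalue other
than $\epsilon$ are acyclic. If the braid has no crossings, then
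$\epsilon=1$ and the claim follows. Otherwise, by induction on the length
of the braid, $\varphi=1$ on every vertex that has a parallel resolution.
The coloring of the oriented resolution by a single pigment is a nonzero
homology class, so $\epsilon=1$. Any other eigencomplex is acyclic and is
confined to one vertex, so it is zero. $\square$

\head{Large $N$.}
Mark a closed braid by a set $I$ that meets every component, and fix
$\ell\ge1$. Let $K$ be the Koszul complex over $\Z[z]$ on the elements
$z_p^\ell$, with generators of tridegree $(0,2\ell,-1)$. Put
$$Y=\big(\HH(F(\sigma))\otimes\kk\big)\otimes_{\Z[z]}K .$$
Its differential $\partial$ preserves the Hochschild degree, so
$Y=\bigoplus Y_j$ as a complex. Write $\cH(\sigma;I,\ell)$ for its
cohomology.

The $q$-degrees in $\HH(F(\sigma))$ are bounded below. So the natural map
$$u:\cH(\sigma)\lra\cH(\sigma;I,\ell)$$
is an isomorphism in any given $q$-degree once $\ell$ is large, whatever
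$I$ is. On the other hand, for fixed $I$ and $\ell$ there is a $\rho$ such
that $\cH(\sigma;I,\ell)$ lies in degrees $|q|\le\rho$. Indeed, for
$\kk=\Z$ it is finitely generated over $R$. It is killed by every
$x_i^\ell$, because $x_i$ is homotopic to the variable of a mark. The
general case follows by universal coefficients.

Let $H_N(\sigma;I,\ell)$ be the cohomology of
$(C_{x^N}(\widehat\sigma)\otimes\kk)\otimes_{\Z[z]}K$. By
Proposition~\ref{resolution}, $\varepsilon$ is a quasi-isomorphism from
$(Y,\partial+d_N)$ to this complex. It takes tridegree $(a,q,t)$ to
homological degree $t$ and to internal degree $q+Na$, which we call the
\emph{$N$-degree}. If $N>2\rho$, then $q+Na$ determines $(a,q)$ for
$|q|\le\rho$. In each $N$-degree at most one $Y_j$ then has cohomology, and
we obtain a canonical isomorphism
$$\kappa_N:\cH(\sigma;I,\ell)\stackrel{\cong}{\lra}H_N(\sigma;I,\ell).$$
To compute it, extend a $\partial$-cocycle $y_j\in Y_j$ to a homogeneous
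cocycle $y_j+y_{j+1}+\dots+y_m$ for $\partial+d_N$, and apply $\varepsilon$
to $y_m$. For large $N$ this description shows that $\kappa_N$ commutes with
the $z_p$, with the maps that add marks, and with the maps that pass from
$\ell+1$ to $\ell$.

Now let $\Sigma$ be a marked cobordism with positive boundary from
$\widehat\sigma$ to $\widehat{\sigma'}$, whose marks $I$ meet every
component of $\widehat\sigma$. Choose further marks $J$ on
$\widehat{\sigma'}$ so that $I\cup J$ meets every component there. Let
$\mathrm{add}_J$ be the map that adds them, and put
\begin{equation}\label{psi}
\Psi_N=\kappa_N^{-1}\circ\mathrm{add}_J\circ\Phi_{x^N}\circ\kappa_N:\
\cH(\sigma;I,\ell)\lra\cH(\sigma';I\cup J,\ell).
\end{equation}
With $\chi=\chi(\Sigma)$, this map takes $N$-degree $q+Na$ to
$(q+\chi)+N(a-\chi)$. So for large $N$ it has tridegree $(-\chi,\chi,0)$.

\head{Changing $N$.}
Consider $\gl_{N+2}$ foams with $P=x^N(x+1)^2$. Choose $\pi\in\Z[x]$
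congruent to $1$ modulo $x^N$ and to $0$ modulo $(x+1)^2$. For a web or a
diagram, we also write $\pi$ for the idempotent obtained by placing this
polynomial on every thin edge.

The next lemma is an explicit integral case of the decomposition theorem
of Rose and Wedrich [RoW]. The twist by a unit is of the kind studied in
[KK].

\begin{lemma}\label{theta}
The category of $\gl_{N+2}$ webs cut down by $\pi$ is isomorphic, as an
ungraded category, to that of $\gl_N$ webs with polynomial $x^N$. The
isomorphism $\Theta$ respects gluing and fixes braid-like foams. It
multiplies a cup or a cap by $(1+x)^{-1}$ and a saddle by $1+x$.
\end{lemma}

\emph{Proof.} Call a foam \emph{small} if each facet is decorated by the
product of the values of $\pi$ on its variables. To evaluate a closed small
foam by (\ref{evaluation}), let $X_1,\dots,X_N$ vary formally near $0$ and
$X_{N+1},X_{N+2}$ near $-1$, and lift $\pi$ to an idempotent. Only
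colorings that avoid the last two pigments contribute. For these
$G_{i,N+1}=G_{i,N+2}=G_i$. Setting $X_{N+1}=X_{N+2}=-1$ therefore gives the
$\gl_N$ sum, with the extra factor $\prod_i(1+X_i)^{-\chi(G_i)}$ in each
term.

For a small foam $G$ between webs with boundary, let $\Theta(G)$ be the
same foam with the $\pi$'s removed and with the factor
$$\prod_i(1+X_i)^{\,n_i-\chi(G_i)}$$
inserted. Here $n_i$ counts the incoming endpoints of the web that have
pigment $i$. This factor is an invertible decoration: a cell of a
triangulation of $G$ lies in $G_i$ exactly when the thickest facet
containing it has pigment $i$. The factor is multiplicative under both
composition and gluing. By the first paragraph, $\Theta$ preserves the
values of closed foams.

Let $\Gamma$ be a closed web. Take dual bases of the $\gl_N$ state spaces
of $\Gamma$ and of its mirror, and lift them through $\Theta$ to
combinations of small foams. The lifts are still dual, so they span a
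direct summand of the image of $\pi$. That image has rank equal to the
number of colorings of $\Gamma$ by the first $N$ pigments, as one sees at
the generic point of the formal deformation. This number is the rank of
the $\gl_N$ state space. So the lifts form a basis, and $\Theta$ is a
well-defined isomorphism on all morphism spaces.

For braid-like foams, cups, caps and saddles, every component of every
$G_i$ meets the boundary webs, so cutting down by $\pi$ makes the foam
small. The exponent of $1+x$ is $0$, $-1$, $-1$ and $1$, respectively.
$\square$

\vspace{0.1in}

In particular, $\Theta\pi C_P(T)=C_{x^N}(T)$, and slides go to slides. We
write $\hot$ for terms of higher $N$-degree. Let $f_P$ and $f_N$ be the maps
of an elementary move in the two theories. Then
\begin{equation}\label{lambda}
\Theta(\pi f_P\pi)\simeq\lambda f_N+\hot,\qquad\lambda=\pm1.
\end{equation}
For Morse moves this is part of the lemma. For a Reidemeister move the
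left side is a homotopy equivalence. By rigidity it is $f_N$ times a unit
of $\Z[x_1,\dots,x_r]/(x_i^N)$, and such a unit has constant term $\pm1$.

Formula (\ref{lambda}) can be applied along a movie. Each complex
$\widetilde C(D)$ splits according to whether the dot on each edge has
eigenvalue $0$ or $-1$. If two edges of one component have different
eigenvalues, the summand is contractible, since the difference of their
dots is both invertible and null-homotopic. Elementary maps commute with
the dots outside the disc where they take place. So the map of a movie is
a sum over the assignments of an eigenvalue to each component of the
surface. If $\Sigma$ has positive boundary, applying $\pi$ at the outgoing
end leaves only the assignment $0$. Hence
\begin{equation}\label{intertwine}
\Theta\pi\,\Phi_P=\big(\lambda(\Sigma)\,\Phi_{x^N}+\hot\big)\,\Theta\pi ,
\end{equation}
where $\lambda(\Sigma)$ is the product of the signs along the movie.

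The same reasoning, with $\pi$ at both ends, applies to the two sides of a
movie move. Their common $\gl_N$ map is a nonzero element of a free abelian
group, so comparing lowest terms shows that they have the same $\lambda$.
Thus $\lambda$ is an invariant of isotopy in $\R^3\times[0,1]$. It equals $1$
on the sweep-around move. Indeed, that move commutes with any cobordism
from the swept tangle to the trivial tangle, and for the trivial tangle it
is isotopic to the constant movie.

We may therefore multiply each elementary $\gl_{N+2}$ map by its $\lambda$
without affecting Proposition~\ref{marked}. We do so successively for
$N=4,6,8,\dots$. From now on $N$ is even and $\lambda=1$.

\begin{prop}\label{stable}
For fixed $\Sigma,I,J,\ell$, we have $\Psi_N=\Psi_{N+2}$ for all large even
$N$.
\end{prop}

\emph{Proof.} Work over $\kk[b]$, with $\deg b=2$ and $P=x^N(x+b)^2$. Then
$$d_P=d_{N+2}+2b\,d_{N+1}+b^2d_N .$$
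Let $y$ be a class of tridegree $(a,q,t)$, represented by $y_j\in Y_j$. We
extend it to a homogeneous cocycle $\widetilde y=y_j+y_{j+1}+\cdots$ of
$(Y[b],\partial+d_P)$, in which $y_{j+r}$ has degree at most $2r$ in $b$.
This is possible by induction on $r$. The element $d_Py_{j+r-1}$ is a
$\partial$-cocycle of degree at most $2r$ in $b$. Its coefficients have
$q$-degree at least $q+2rN>\rho$, so they are coboundaries.

The constant term of $\widetilde y$ computes $\kappa_{N+2}(y)$. The
coefficients of $b^{2r}$ in the $y_{j+r}$ form a cocycle for
$\partial+d_N$ that computes $\kappa_N(y)$, and all other coefficients have
higher $N$-degree. The element $\varepsilon(f)$ is a braid-like foam
applied to $m$ cups. So at $b=1$, Lemma~\ref{theta} gives
$\Theta\pi\varepsilon(f)=\varepsilon\big(f\prod_i(1+x_i)^{-1}\big)$.
Identifying $\widetilde y$ with its class under $\varepsilon$, we obtain
\begin{equation}\label{ends}
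\widetilde y\,|_{b=0}=\kappa_{N+2}(y),\qquad
\Theta\pi(\widetilde y\,|_{b=1})=\kappa_N(y)+\hot
\end{equation}
The same construction applies at the outgoing end.

Now consider the homogeneous class $v=\mathrm{add}_J\Phi_P(\widetilde y)$.
Take a cocycle representing it. Its component of least Hochschild degree is
a $\partial$-cocycle, and can be removed by subtracting lifts and a
coboundary. Repeating this, we get
$$v=\sum_\nu b^{n_\nu}\,\widetilde y_\nu ,$$
where the $y_\nu$ are nonzero classes in $\cH(\sigma';I\cup J,\ell)$ with the
same $t$ and with distinct pairs $(a,q)$. Let $y'$ be the one of tridegree
$(a-\chi,q+\chi,t)$, or zero if there is none.

By homogeneity, and because $N$ is large, $n_\nu=0$ holds only for this
tridegree. Setting $b=0$ gives $\Psi_{N+2}(y)=y'$. Setting $b=1$ and using
(\ref{intertwine}) and (\ref{ends}) gives
$$\sum_\nu\big(\kappa_N(y_\nu)+\hot\big)=\kappa_N(\Psi_N(y))+\hot$$
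The classes $\kappa_N(y_\nu)$ are nonzero and have distinct $N$-degrees. None
of these degrees is below $(q+\chi)+N(a-\chi)$, for otherwise the lowest
one would survive on the left. Comparing the terms in this degree gives
$\Psi_N(y)=y'$. $\square$

\vspace{0.1in}
We write $\Psi$ for the stable value of $\Psi_N$.

\head{Removing the marks.}
Let $\Sigma$ have positive boundary. Call a system of disjoint arcs in
$\Sigma$ \emph{admissible} if each arc runs from $L_0$ to $L_1$ and some arc
starts on each component of $L_0$. The arcs need not be monotone.

\begin{lemma}\label{arcs}
Any finite subset of $L_0$ is the set of initial points of disjoint arcs
to $L_1$. Any two admissible systems are connected by a sequence of
admissible systems in which each step adds or removes arcs.
\end{lemma}

\emph{Proof.} After cutting $\Sigma$ along arcs from $L_0$ to $L_1$, every
piece still meets $L_1$. So the arcs can be chosen one at a time.

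Disjoint admissible systems are connected through their union. In
particular we may replace a system by a nearby parallel copy, and assume
that two given systems $\gamma,\gamma'$ are transverse, with distinct
endpoints. Suppose that $\alpha\in\gamma$ meets $\gamma'$, and let its last
intersection point lie on $\alpha'\in\gamma'$. Form an arc that runs
alongside $\alpha'$ up to this point and then alongside $\alpha$ to $L_1$,
choosing the sides so that it crosses neither arc at the turn. It is
disjoint from $\gamma'$. Adding it to $\gamma'$ and then removing $\alpha'$
lowers the number of intersections with $\gamma$. $\square$

\begin{lemma}\label{monotone}
Any system of disjoint arcs from the bottom to the top of
$\R^3\times[0,1]$ is isotopic rel boundary to a monotone system. Any isotopy
between monotone systems can be deformed, keeping its ends fixed, to an
isotopy through monotone systems.
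\end{lemma}

\emph{Proof.} Let $E_r\supset M_r$ be the spaces of all systems and of
monotone systems of $r$ arcs, fixed near the boundary. We show by induction
that both are connected and that $\pi_1M_r\to\pi_1E_r$ is onto.

Forgetting the last arc gives fibrations over $E_{r-1}$ and $M_{r-1}$. Over
a monotone system, the fibres are the spaces of all embedded arcs and of
monotone arcs in its complement
$W\cong(\R^3\setminus\{r-1\text{ points}\})\times[0,1]$. This is a simply
connected $4$-manifold, so both fibres are connected. The monotone arcs
form a space homotopy equivalent to the space of all paths in $W$ with the
given ends. Dax's theorem ([G], [Ko]) says that for a simply connected
$4$-manifold, $\pi_1$ of the space of embedded arcs injects into $\pi_1$ of
the space of paths. So the two fibres have the same fundamental group, and
the exact sequences of the fibrations complete the induction. $\square$

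\vspace{0.1in}

\emph{Proof of Theorem~\ref{main}.} Move $\Sigma$ off $\infty\times[0,1]$,
choose an admissible system, and make it monotone by an ambient isotopy.
For a homogeneous $y\in\cH(\sigma)$ choose $\ell$ so large that $u$ is an
isomorphism in tridegree $\deg y+(-\chi,\chi,0)$ at the outgoing end, and
set
\begin{equation}\label{definition}
\cH(\Sigma)\,y=u^{-1}\,\Psi\,u(y).
\end{equation}
Every identity that we check involves finitely many choices, so one large
$N$ serves for all of them.

The result does not depend on $J$ or $\ell$, because $u$, $\kappa_N$ and
$\Phi_{x^N}$ commute with adding marks and with passing from $\ell+1$ to
$\ell$. Suppose that two marked cobordisms are isotopic in
$S^3\times[0,1]$ by an isotopy that carries the arcs along. Generically the
arcs avoid $\infty\times[0,1]$. By Lemma~\ref{monotone} and the isotopy
extension theorem, we can keep them monotone throughout. By
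Proposition~\ref{marked}, the two cobordisms give the same map. Thus
(\ref{definition}) depends only on the isotopy class of $\Sigma$ with its
arcs.

Forgetting arcs is restriction of scalars, and adding a Koszul factor is
natural in the derived category. So an admissible system gives the same map
as any admissible subsystem. By Lemma~\ref{arcs}, the map does not depend on
the arcs.

For a composite, choose arcs on $\Sigma_1$ and extra marks $J$ at its
outgoing end. Then choose arcs on $\Sigma_2$ that start at $I\cup J$.
Proposition~\ref{marked} gives the composition law. A product cobordism
with vertical arcs gives the identity. This proves (a), and (d) holds by
construction.

For the first identity in (b), include an arc from $c$ to $c'$ and use
linearity over its variable. For the second, take $P=x^N+bx^n$ over
$\kk[b]/(b^2)$, with $N$ large. This first-order deformation defines a
connecting homomorphism on $H_N(\sigma;I,\ell)$. It commutes with
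$\mathrm{add}_J\Phi_{x^N}$, since that map is defined over $S$. For a cocycle
$y_j+y_{j+1}+\cdots$ of $\partial+d_N$ we have
$$(\partial+d_P)(y_j+y_{j+1}+\cdots)=b\,(d_ny_j+d_ny_{j+1}+\cdots).$$
So $\kappa_N$ identifies the connecting homomorphism with $d_n$.

For (c), put the marks on the closing arcs. By rigidity, the image of
Rouquier's equivalence under (F2) is, up to sign, the map of the
corresponding move in (F3). Rouquier's equivalence consists of bimodule
maps, so it commutes with $d_N$ and $\varepsilon$, and hence with $\kappa_N$.
$\square$

\head{Reduced homology and ribbon concordance.}
The theory $\mathrm{HHH}(\sigma)$ of [Kh] is defined over $\Q$, using the
ring $\overline R$ generated by the differences $x_i-x_{i+1}$.

\begin{cor}
Isotopies of nonempty links, concordances between them, and connected
cobordisms between them induce maps on $\mathrm{HHH}$. These maps respect
composition and are invariant under isotopy rel boundary.
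\end{cor}

\emph{Proof.} Take $\kk=\Q$. Then $R\otimes\Q=\overline R[e_1]$, and $e_1$ acts
in the same way on both sides of a Soergel bimodule. So
$$\cH(\sigma)=\mathrm{HHH}(\sigma)\otimes\Q[e_1]\otimes\Lambda[de_1],$$
and $d_0$ is multiplication by $de_1$. Let $\overline x$ be the average of
the $x_c$ over the components of the link. It acts as $e_1/m$ plus an
element of $\overline R$. Therefore
$\mathrm{HHH}(\sigma)=\cH(\sigma)/(\mathrm{im}\,d_0+\mathrm{im}\,\overline x)$.
By (b), the maps of the listed cobordisms commute with $d_0$ and
$\overline x$. $\square$

\vspace{0.1in}

As an application we carry the argument of [Z] and [LZ], extended to
$\gl_N$ in [Ka], over to triply-graded homology with arbitrary
coefficients.

\begin{cor}
If $\Sigma$ is a concordance from $L_0$ to $L_1$ with no local maxima, then
$\cH(\Sigma)$ maps $\cH(L_0)$ isomorphically onto a direct summand of
$\cH(L_1)$.
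\end{cor}

\emph{Proof.} Let $\overline\Sigma$ be the reverse concordance. The composite
$\overline\Sigma\circ\Sigma$ creates some circles, attaches bands, undoes
the bands, and caps off the circles. Put the marks on $L_0$, away from the
bands. In $\gl_N$ foams, a saddle followed by its reverse is multiplication
by $\pm\sum_{i+j=N-1}x^iy^j$, where $x,y$ are the dots at the two feet of the
band. Dots move along components by $\Z[z]$-linear homotopies. The bands
form a forest in which each tree contains one component of $L_0$. Capping
off a circle at a leaf replaces its sum by $\pm1$. Removing leaves one at a
time gives $\Phi_{x^N}(\overline\Sigma\circ\Sigma)=\pm1$. Hence
$\cH(\overline\Sigma)\cH(\Sigma)=\pm1$. $\square$

\vspace{0.1in}

\emph{Remark:} The isomorphisms for Markov moves and the maps for saddles
are obtained here from (\ref{definition}). We have not compared them with
the explicit maps written down in [KR] and [EKr].

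\head{References}
[Ab] N.~Abe, A bimodule description of the Hecke category,
\emph{Compos. Math.} {\bf 157} (2021).

\noindent
[BLS] J.~Baldwin, A.~Levine and S.~Sarkar, Khovanov homology and knot Floer
homology for pointed links, arXiv:1512.05422.

\noindent
[BC] W.~Ballinger and L.~Conners, HOMFLY homology for oriented tangles,
arXiv:2611.09367.

\noindent
[BN] D.~Bar-Natan, Khovanov's homology for tangles and cobordisms,
\emph{Geom. Topol.} {\bf 9} (2005).

\noindent
[CS] J.~S.~Carter and M.~Saito, Knotted surfaces and their diagrams,
Amer. Math. Soc., 1998.

\noindent
[CG] R.~Cohen and V.~Godin, A polarized view of string topology, in
\emph{Topology, geometry and quantum field theory}, Cambridge Univ. Press,
2004.

\noindent
[ETW] M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, Functoriality of colored
link homologies, \emph{Proc. Lond. Math. Soc.} {\bf 117} (2018),
arXiv:1703.06691.

\noindent
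[EKh] B.~Elias and M.~Khovanov, Diagrammatics for Soergel categories,
\emph{Int. J. Math. Math. Sci.} (2010).

\noindent
[EKr] B.~Elias and D.~Krasner, Rouquier complexes are functorial over braid
cobordisms, \emph{Homology Homotopy Appl.} {\bf 12} (2010).

\noindent
[G] D.~Gabai, Self-referential discs and the light bulb lemma,
arXiv:2006.15450.

\noindent
[HN] M.~Hedden and Y.~Ni, Khovanov module and the detection of unlinks,
\emph{Geom. Topol.} {\bf 17} (2013).

\noindent
[Ka] S.~Kang, Link homology theories and ribbon concordances,
arXiv:1909.06969.

\noindent
[Kh] M.~Khovanov, Triply-graded link homology and Hochschild homology of
Soergel bimodules, \emph{Internat. J. Math.} {\bf 18} (2007).

\noindent
[KK] M.~Khovanov and N.~Kitchloo, A deformation of Robert--Wagner foam
evaluation and link homology, preprint, 2020.

\noindent
[KRW] M.~Khovanov, L.-H.~Robert and E.~Wagner, A foamy approach to Soergel
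bimodules, arXiv:2603.22957.

\noindent
[KR] M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology
II, \emph{Geom. Topol.} {\bf 12} (2008).

\noindent
[Ko] D.~Kosanovi\'c, On homotopy groups of spaces of embeddings of an arc or
a circle: the Dax invariant, arXiv:2111.03041.

\noindent
[Kr] D.~Krasner, Integral HOMFLY-PT and sl(n)-link homology,
arXiv:0910.1790.

\noindent
[LZ] A.~Levine and I.~Zemke, Khovanov homology and ribbon concordance,
arXiv:1903.01546.

\noindent
[MV] M.~Mackaay and P.~Vaz, The diagrammatic Soergel category and
sl(N)-foams, for $N\ge4$, arXiv:0911.2485.

\noindent
[MWW] S.~Morrison, K.~Walker and P.~Wedrich, Invariants of 4-manifolds from
Khovanov--Rozansky link homology, \emph{Geom. Topol.} {\bf 26} (2022),
arXiv:1907.12194.

\noindent
[N] G.~Nahm, Basepoints in Khovanov homology and nonorientable surfaces,
arXiv:2605.08457.

\noindent
[PS] C.~Peskine and L.~Szpiro, Dimension projective finie et cohomologie
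locale, \emph{Publ. Math. IH\'ES} {\bf 42} (1973).

\noindent
[QR] H.~Queffelec and D.~Rose, The $\mathfrak{sl}_n$ foam 2-category,
\emph{Adv. Math.} {\bf 302} (2016).

\noindent
[QRS] H.~Queffelec, D.~Rose and A.~Sartori, Annular evaluation and link
homology, arXiv:1802.04131.

\noindent
[Ra] J.~Rasmussen, Some differentials on Khovanov--Rozansky homology,
\emph{Geom. Topol.} {\bf 19} (2015).

\noindent
[RW] L.-H.~Robert and E.~Wagner, A closed formula for the evaluation of
foams, \emph{Quantum Topol.} {\bf 11} (2020).

\noindent
[RoW] D.~Rose and P.~Wedrich, Deformations of colored $\mathfrak{sl}_N$ link
homologies via foams, \emph{Geom. Topol.} {\bf 20} (2016).

\noindent
[R] R.~Rouquier, Categorification of the braid groups, arXiv:math/0409593.

\noindent
[W] H.~Wu, Braids, transversal links and the Khovanov--Rozansky theory,
\emph{Trans. Amer. Math. Soc.} {\bf 360} (2008).

\noindent
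[Z] I.~Zemke, Knot Floer homology obstructs ribbon concordance,
\emph{Ann. of Math.} {\bf 190} (2019).

\end{document}
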